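\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theoint}{Theorem}
\renewcommand{\thetheoint}{\Alph{theoint}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{hypothesis}{Hypothesis $\mathrm{Z}(\theta)$}
\theoremstyle{remark}
\newtheorem{remint}{Remark}
\newtheorem*{notations}{Notation}
\numberwithin{equation}{section}
\DeclareMathOperator{\sym}{Sym}
\newcommand{\Hk}{\mathcal{H}_k}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\sumst}{\sideset{}{^*}\sum}

\title{Murmurations in a single space of modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

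\begin{document}
\maketitle

\section{Introduction and statement of the results}

\subsection{Description of the family and of the statistic}
We show in this paper that murmurations can be seen inside one space of cusp forms of level one, with no average over the weight. This holds for almost all weights and does not rest on any unproved hypothesis.

Let us begin with the objects involved. For an even integer $k$, let $\Hk$ be the set of primitive holomorphic cusp forms of weight $k$ for $SL_2(\mathbb{Z})$. It has $k/12+O(1)$ elements. The Hecke eigenvalues $\lambda_f(n)$ of $f\in\Hk$ are normalised so that $|\lambda_f(p)|\le 2$. The sign of the functional equation of $L(f,s)$ is $i^k$, and we take
\[
N(k)\coloneqq\left(\frac{k-1}{4\pi}\right)^2
\]
as its analytic conductor. A \emph{murmuration} is a correlation between the sign and the eigenvalues $\lambda_f(p)$, at primes $p$ comparable with the conductor.

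We fix once and for all an interval $E=[e_1,e_2]$ with $0<e_1<e_2$, of length $|E|$. For a finite set $\cW$ of large even weights and a large real number $N$, the correlation is measured by
\[
\cM(\cW,N)\coloneqq\sqrt{N}\;
\frac{\displaystyle\sum_{p/N\in E}\log p\sum_{k\in\cW}\sum_{f\in\Hk}i^k\lambda_f(p)}
{\displaystyle\sum_{p/N\in E}\log p\sum_{k\in\cW}\sum_{f\in\Hk}1}.
\]
Its limit is described by the atomic measure
\[
\nu\coloneqq\frac{1}{\zeta(2)}\sum_{\substack{a,q\ge1\\(a,q)=1}}
\frac{\mu(q)^2}{\varphi(q)^2\sigma(q)}\left(\frac qa\right)^3\delta_{(q/a)^2},
\]
which was found by J.~Bober, A.~Booker, M.~Lee \& D.~Lowry-Duda \cite{BBLL}. Since the endpoints of $E$ may be atoms, we set for $0\le t\le1$
\[
\nu_t(E)\coloneqq\nu\bigl((e_1,e_2)\bigr)+(1-t)\,\nu(\{e_1\})+t\,\nu(\{e_2\}).
\]

\begin{remint}\label{rem_known}
Murmurations were discovered numerically for elliptic curves by Y.-H.~He, K.-H.~Lee, T.~Oliver \& A.~Pozdnyakov \cite{HLOP}. They were first proved, for newforms of growing level, by N.~Zubrilina \cite{Zu}. For our family, the known result is \cite[Theorem 1.1]{BBLL}. It assumes the Generalised Riemann Hypothesis (GRH) for Dirichlet and for modular $L$-functions. It states that $\cM(\cW,N(K))$ tends to $\nu_{1/2}(E)/|E|$ when $\cW$ consists of the weights $|k-K|\le H$ in one class modulo $4$ and
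\[
K^{5/6+\eps}<H<K^{1-\eps}.
\]
(The conductor used there is $N(K)+O(1)$, which moves only $O(1)$ primes.) A counterpart for Maass forms is given in \cite{BLLSZ}.
\end{remint}

\subsection{Murmurations for a single weight}
Our main result takes for $\cW$ a set with one element.

\begin{theoint}\label{thm_A}
Let $\eta>0$ and $A>0$. We have
\begin{equation}\label{eq_single}
\left|\cM\bigl(\{k\},N(k)\bigr)-\frac{\nu_{1/3}(E)}{|E|}\right|\le\eta
\end{equation}
for all even integers $k\le K$, with at most $O_{E,\eta,A}\bigl(K(\log K)^{-A}\bigr)$ exceptions.
\end{theoint}

\begin{remint}
To our knowledge, this is new even under GRH. For one weight, the numerator of the quotient defining $\cM$ has predicted size $k^2$. Applying GRH to each form only gives the bound $O(k^{2+\eps})$. We do not prove that the exceptional set is finite.
\end{remint}

\begin{remint}
For one weight, an atom at an endpoint of $E$ is not halved. It counts for two thirds at the left endpoint and for one third at the right one. These proportions come from the behaviour of a Bessel function at its turning point (see Lemma \ref{lem_airy}).
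\end{remint}

The size of the exceptional set depends on how close to the line $\Re s=1$ the zeros of Dirichlet $L$-functions can be. For $1/2\le\theta<1$, consider the following statement.

\begin{hypothesis}
No Dirichlet $L$-function vanishes in the half-plane $\Re s>\theta$.
\end{hypothesis}

\begin{theoint}\label{thm_B}
If $\mathrm{Z}(\theta)$ holds, then the number of exceptions in Theorem \ref{thm_A} is $O_{E,\eta,\eps}\bigl(K^{1-(1-\theta)/100+\eps}\bigr)$.
\end{theoint}

\begin{remint}
Hypothesis $\mathrm{Z}(7/8)$ is the main result of the recent preprint \cite{OAI}, and $\mathrm{Z}(1/2)$ has been announced in \cite{Al}. Neither is used in Theorem \ref{thm_A} or in Theorem \ref{thm_C} below.
\end{remint}

\subsection{Murmurations in every short window of weights}
If no exception is allowed, we still need an average over the weight, but a much shorter one than in Remark \ref{rem_known}.

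\begin{theoint}\label{thm_C}
Let $\eps>0$ and $k_0\in\{0,2\}$. Let $\cW$ be the set of integers $k\equiv k_0\pmod 4$ with $|k-K|\le H$. If $K\to\infty$ with $H\ge K^{1/2+\eps}$ and $H=o(K)$, then
\[
\cM\bigl(\cW,N(K)\bigr)\longrightarrow\frac{\nu_{1/2}(E)}{|E|}.
\]
\end{theoint}

\begin{remint}
This removes both Riemann hypotheses from \cite[Theorem 1.1]{BBLL} and lowers the exponent from $5/6$ to $1/2$. The cut-offs in $p$ and in $k$ remain sharp.
\end{remint}

\begin{remint}
The proof in \cite{BBLL} uses the Eichler--Selberg trace formula, whereas ours uses Petersson's. P.~Sarnak \cite{Sa} observed that the work of H.~Iwaniec, W.~Luo \& P.~Sarnak \cite{ILS} contains, under GRH, a murmuration in which the forms are counted with harmonic weights. C.~Kuan \& D.~Lesesvre \cite{KL} study that weighted average over Gaussian windows of width at least $K^{1/3+\eps}$, assuming GRH for Dirichlet $L$-functions. Harmonic weights change the limit, and D.~Lowry-Duda \cite[\S 3]{LD} points out the difficulty of passing from the weighted law to the unweighted one. Propositions \ref{prop_remove} and \ref{prop_main} carry out this passage.
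\end{remint}

\subsection{Sketch of the proofs}
We first remove the harmonic weight with a truncated Dirichlet series for $L(\sym^2f,1)$, as in \cite{KM} and \cite{ILS}. The large sieve inequality of J.-M.~Deshouillers \& H.~Iwaniec \cite{DI} is too weak to handle the whole sum, but it does handle the error made in this truncation. Petersson's formula then leaves us with
\[
\sum_{\ell\ll L}\ \sum_{c\ll\ell}\frac{k-1}{\ell c}\sum_{p}S(p,\ell^2;c)\,
J_{k-1}\!\left(\frac{4\pi\ell\sqrt p}{c}\right)\log p,
\]
where $L$ is a power of $k$. We expand the Kloosterman sum into Dirichlet characters. The trivial character gives the measure $\nu$: the pair $(\ell,c)$ contributes to the atom at $(c/\ell)^2$. The rest is a sum over zeros, to which we apply a zero-density estimate. This substitute for GRH was used for one-level densities by L.~Devin, D.~Fiorilli \& A.~S\"odergren \cite{DFS}.

For one weight, adding up the contributions of the zeros in absolute value gives too much, even if they all lie on the critical line. We gain from the fact that the functions $\sqrt{k-1}\,J_{k-1}(a\sqrt x)$, for $k$ even, are orthonormal with respect to $\mathrm{d}x/x$, whatever the value of $a>0$. Bessel's inequality therefore replaces the sum over the zeros by its mean square. For a window of weights, we use instead two telescoping identities for the Mellin transform of $J_{k-1}$.

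\subsection{Organisation of the paper}
Section \ref{sec_back} states the results that we quote on cusp forms and on zeros of Dirichlet $L$-functions. In Section \ref{sec_tech} we remove the harmonic weights, prove an explicit formula for the correlation and evaluate its main term. Theorems \ref{thm_A} and \ref{thm_B} are proved in Section \ref{sec_single}, and Theorem \ref{thm_C} in Section \ref{sec_window}. Appendix \ref{sec_tool} gathers what we need on Bessel functions and Kloosterman sums, together with a maximal inequality.

\begin{notations}
The main parameter is a real number $K\to\infty$. The letter $k$ denotes an even integer and $p$ a prime. We put
\[
\cK\coloneqq\{k\text{ even}:|k-K|\le K/10\},\qquad\cI\coloneqq[K^2/C,CK^2].
\]
Here $C=C(E)\ge1$ is so large that $\cI$ contains $[e_1N(x),e_2N(x)]$ whenever $|x-K|\le K/10$. By an \emph{interval} $I$ we mean a set $(x_1,x_2]\subset\cI$. Implied constants may depend on $E$ and on $\eps$, a small positive number which need not be the same at each occurrence. A star on a sum restricts it to primitive characters, the character modulo $1$ included.
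\end{notations}

\section{Automorphic and analytic background}\label{sec_back}

\subsection{Automorphic background}

\subsubsection{The trace formula}
The harmonic weight of $f\in\Hk$ is
\[
\omega_f\coloneqq\frac{\Gamma(k-1)}{(4\pi)^{k-1}\langle f,f\rangle}.
\]
For $m,n\ge1$, Petersson's formula \cite[Chapter 14]{IK} reads
\begin{equation}\label{eq_pet}
\sum_{f\in\Hk}\omega_f\lambda_f(m)\lambda_f(n)=\delta_{m,n}+2\pi i^k\sum_{c\ge1}\frac{S(m,n;c)}{c}J_{k-1}\!\left(\frac{4\pi\sqrt{mn}}{c}\right).
\end{equation}

\subsubsection{The symmetric square}
For $\Re s>1$, let
\[
Z_f(s)\coloneqq\sum_{\ell\ge1}\frac{\lambda_f(\ell^2)}{\ell^s}=\frac{L(\sym^2f,s)}{\zeta(2s)}.
\]
By \cite{Sh}, the function $L(\sym^2f,s)$ is entire and satisfies a functional equation of degree $3$. Its analytic conductor at $1/2+it$ is $O(k^2(1+|t|)^3)$. We also have $\omega_f=2\pi^2/((k-1)L(\sym^2f,1))$, see \cite[\S\S 2--3]{ILS}. In other words,
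\begin{equation}\label{eq_one}
1=\frac{k-1}{12}\,\omega_fZ_f(1).
\end{equation}

\subsection{Background on zeros of Dirichlet $L$-functions}
Let $\chi$ be a primitive character of conductor $r$. The non-trivial zeros of $L(s,\chi)$ are written $\rho=\beta+i\gamma$ and are counted with multiplicity. There are $O(\log(r(|t|+2)))$ of them with $|\gamma-t|\le1$. They are permuted by $\rho\mapsto1-\overline\rho$. Hence, when we bound a sum of positive terms which increase with $\beta$, we may keep only the zeros with $\beta\ge1/2$.

For $2\le T\le x$, the truncated explicit formula \cite[Proposition 5.25]{IK} is
\begin{equation}\label{eq_explicit}
\sum_{n\le x}\Lambda(n)\chi(n)=\delta_{r,1}\,x-\sum_{|\gamma|\le T}\frac{x^\rho-1}{\rho}+O\!\left(\frac xT\log^2(rx)\right).
\end{equation}

The next estimate follows from H.~Montgomery's \cite[Theorem 12.2]{Mo}. The exponent given there is $3u/(1+u)$ for $u\ge1/5$ and $2u/(1-u)$ for $u\le1/5$, and it is at most $\kappa(u)$ in both ranges.

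\begin{proposition}\label{prop_density}
Let $R\ge1$, $U\ge2$ and $0\le u\le1/2$. Then
\[
\sum_{r\le R}\ \sumst_{\chi\bmod r}\#\{\rho:\beta\ge1-u,\ |\gamma|\le U\}\ll(R^2U)^{\kappa(u)}\log^{14}(RU),
\]
where $\kappa(u)\coloneqq\min\bigl(3u/(1+u),\,5u/2\bigr)\le1$.
\end{proposition}

Zero-free regions enter our estimates only through the quantity
\[
\Omega\coloneqq\min\ rK^{1-\beta},
\]
the minimum being taken over the zeros with $|\gamma|\le K^2$ of all primitive characters of conductor $r\le K$.

\begin{lemma}\label{lem_omega}
For every $A>0$, we have $\Omega\gg_A(\log K)^A$. Under $\mathrm{Z}(\theta)$, we have $\Omega\ge K^{1-\theta}$.
\end{lemma}

\begin{proof}
The second claim is clear. For the first, we may assume that $r\le(\log K)^A$. By \cite[Kapitel VIII, Satz 6.2]{Pr}, every zero except possibly a real one satisfies
\[
1-\beta\gg\bigl(\log r+\log^{4/5}(|\gamma|+3)\bigr)^{-1}.
\]
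By Siegel's theorem, a real zero satisfies $1-\beta\gg_Ar^{-1/(2A)}$. In both cases $1-\beta\gg_A(\log K)^{-4/5}$, so that $K^{1-\beta}$ exceeds any fixed power of $\log K$ for large $K$.
\end{proof}

\section{Main technical ingredients}\label{sec_tech}

\subsection{Large sieve inequalities for cusp forms}
We use \cite[Theorem 2]{DI} for holomorphic forms of level one, in the following shape.

\begin{proposition}\label{prop_sieve}
For $M\ge1$ and any complex numbers $a_n$,
\[
\sum_{k\in\cK}\sum_{f\in\Hk}\omega_f\Bigl|\sum_{n\le M}a_n\lambda_f(n)\Bigr|^2\ll(KM)^\eps\left(K+\frac MK\right)\sum_{n\le M}|a_n|^2.
\]
\end{proposition}

We also need a version for a short window of weights. General inequalities of this kind are due to J.~Lam \cite{Lam}. The case that we require has a quick proof.

\begin{lemma}\label{lem_local}
Let $1\le H\le K/10$ and $1\le M\le2K$. If $a_\ell\ll1/M$ for $M<\ell\le2M$, then
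\[
\sum_{|k-K|\le H}\sum_{f\in\Hk}\omega_f\Bigl|\sum_{M<\ell\le2M}a_\ell\lambda_f(\ell^2)\Bigr|^2\ll K^\eps\left(\frac HM+1\right).
\]
\end{lemma}

\begin{proof}
Put $\Delta\coloneqq\max(H,M^2K^{\eps-1})$. If $\Delta>K/10$, then $M\gg K^{1-\eps/2}$ and Proposition \ref{prop_sieve} gives the bound $K^\eps(K+M^2/K)/M\ll K^{2\eps}$.

Assume that $\Delta\le K/10$. Let $g\ge0$ be a smooth function which equals $1$ for $|x-K|\le\Delta$, vanishes for $|x-K|\ge2\Delta$ and satisfies $g^{(m)}\ll_m\Delta^{-m}$. For $j\ge0$, the first recurrence in \eqref{eq_rec} gives
\[
\sum_ki^kg(k)J_{k-1+j}(y)=\frac y2\sum_ki^k\left(\frac{g(k)}{k-1+j}-\frac{g(k+2)}{k+1+j}\right)J_{k+j}(y).
\]
The new coefficient satisfies the same bounds as $g$, multiplied by $(K\Delta)^{-1}$. Iterating this identity and using $|J_m|\le1$, we get
\[
\sum_ki^kg(k)J_{k-1}(y)\ll_j\Delta\left(\frac{y}{K\Delta}\right)^j.
\]
Now majorise the window by $g$, expand the square and apply \eqref{eq_pet}. In the off-diagonal terms, $y=4\pi\ell\ell'/c\ll K^{1-\eps}\Delta/c$. They contribute $O(1)$ if $j$ is large enough. The diagonal terms contribute $O(\Delta/M)=O(H/M+K^\eps)$.
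\end{proof}

\subsection{Removal of the harmonic weights}
Fix a smooth function $V\colon[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. For $L\ge1$, define
\[
Z_f^L\coloneqq\sum_{\ell\ge1}V\!\left(\frac\ell L\right)\frac{\lambda_f(\ell^2)}{\ell}.
\]

\begin{lemma}\label{lem_tail}
If $1\le H\le K/10$ and $1\le L\le K$, then
\[
\sum_{|k-K|\le H}\sum_{f\in\Hk}\omega_f\bigl|Z_f(1)-Z_f^L\bigr|^2\ll K^\eps\left(\frac HL+1\right).
\]
\end{lemma}

\begin{proof}
The difference $Z_f^K-Z_f^L$ is a sum over $L<\ell\le2K$ with coefficients $O(1/\ell)$. After a dyadic subdivision, Lemma \ref{lem_local} shows that it satisfies the stated bound. It remains to prove that
\begin{equation}\label{eq_tailK}
\sum_{k\in\cK}\sum_{f\in\Hk}\omega_f\bigl|Z_f(1)-Z_f^K\bigr|^2\ll K^\eps.
\end{equation}
The Mellin transform $\widetilde V$ of $V$ decays rapidly in vertical strips. Its only pole is at $0$, and it is simple with residue $1$. Write
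\[
Z_f^K=\frac1{2\pi i}\int_{(1)}Z_f(1+s)\widetilde V(s)K^s\dd s
\]
and move the contour to $\Re s=-1/2$. Since $1/\zeta(1+2it)\ll\log(|t|+2)$, we obtain
\begin{equation}\label{eq_contour}
Z_f(1)-Z_f^K\ll K^{-1/2}\int_{\mathbb{R}}\frac{|L(\sym^2f,1/2+it)|}{(1+|t|)^{10}}\dd t.
\end{equation}
Put $X\coloneqq(K^2(1+|t|)^3)^{1/2+\eps}$. We truncate the approximate functional equation \cite[Theorem 5.3 and Proposition 5.4]{IK} at $X$, and then insert the Mellin integral defining its weight function. This gives
\[
L(\sym^2f,1/2+it)\ll1+X^\eps\int_{\mathbb{R}}\Bigl|\sum_{d^2\ell\le X}\frac{\lambda_f(\ell^2)}{(d^2\ell)^{1/2+\eps+it+iv}}\Bigr|e^{-v^2/2}\dd v.
\]
For each $d$ and $v$, apply Proposition \ref{prop_sieve} with $M=X^2$. By Minkowski's inequality,
\[
\sum_{k\in\cK}\sum_{f\in\Hk}\omega_f|L(\sym^2f,1/2+it)|^2\ll K^{1+\eps}(1+|t|)^4.
\]
Together with \eqref{eq_contour}, this proves \eqref{eq_tailK}.
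\end{proof}

For an interval $I$, set
\[
P_f(I)\coloneqq\sum_{p\in I}\lambda_f(p)\log p,\qquad
\cT_k(I)\coloneqq i^k\sum_{f\in\Hk}P_f(I).
\]
Guided by \eqref{eq_one}, we approximate $\cT_k(I)$ by
\[
\cT_k^L(I)\coloneqq i^k\,\frac{k-1}{12}\sum_{f\in\Hk}\omega_fZ_f^LP_f(I).
\]

\begin{proposition}\label{prop_remove}
Let $1\le H\le K/10$ and $1\le L\le K$. For any choice of intervals $I_k$,
\[
\sum_{|k-K|\le H}\bigl|\cT_k(I_k)-\cT_k^L(I_k)\bigr|\ll K^{5/2+\eps}\left(\frac HL+1\right)^{1/2}.
\]
\end{proposition}

\begin{proof}
The intervals $I_k$ have $O(K)$ endpoints altogether. By Proposition \ref{prop_sieve} and Lemma \ref{lem_max}, applied to the counting measure,
\[
\sum_{|k-K|\le H}\sum_{f\in\Hk}\omega_f|P_f(I_k)|^2\ll K^{1+\eps}\sum_{p\in\cI}\log^2p\ll K^{3+\eps}.
\]
By \eqref{eq_one}, we have $\cT_k(I_k)-\cT^L_k(I_k)\ll K\sum_f\omega_f|Z_f(1)-Z_f^L|\,|P_f(I_k)|$. The Cauchy--Schwarz inequality and Lemma \ref{lem_tail} finish the proof.
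\end{proof}

\subsection{An explicit formula for the correlation}
Put $C_1\coloneqq40\pi\sqrt C+\sqrt{e_2}$. Let $\mathcal{X}$ be the set of triples $(\ell,c,\chi)$ such that $\ell\le2L$, $c\le C_1\ell$ and $\chi$ is a primitive character whose conductor $r$ divides $c$. In particular $r\ll L$. With the coefficients $s(\ell,c,\chi)$ of Lemma \ref{lem_kloos}, define
\[
w(\ell,c,\chi)\coloneqq\frac{\pi}{6}\,V\!\left(\frac\ell L\right)\frac{s(\ell,c,\chi)}{\ell c}.
\]
Suppose that $L\le K$ and write $c=rd$. By that lemma, $w(\ell,c,\chi)\ll(\log K)(d,\ell)/(\ell rd^2)$. Since $\sum_{\ell\le2L}(d,\ell)/\ell\ll\tau(d)\log K$, we have for each $\chi$
\begin{equation}\label{eq_weights}
\sum_{\ell,c\,:\,(\ell,c,\chi)\in\mathcal{X}}|w(\ell,c,\chi)|\ll\frac{\log^2K}{r}.
\end{equation}
Let $\mathbf{1}$ be the character modulo $1$. The main term will be
\[
M_k(I)\coloneqq\sum_{\ell\le2L}\ \sum_{c\le C_1\ell}w(\ell,c,\mathbf{1})\int_I(k-1)J_{k-1}\!\left(\frac{4\pi\ell\sqrt x}{c}\right)\mathrm{d}x.
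\]
The contribution of the zeros up to height $T$ will be
\[
D_k(I)\coloneqq\sum_{(\ell,c,\chi)\in\mathcal{X}}w(\ell,c,\chi)\sum_{|\gamma|\le T}\int_Ix^{\rho-1}(k-1)J_{k-1}\!\left(\frac{4\pi\ell\sqrt x}{c}\right)\mathrm{d}x,
\]
where $\rho$ runs over the non-trivial zeros of $L(s,\chi)$.

\begin{proposition}\label{prop_formula}
Let $1\le L\le K^{1/2}$ and $K\le T\le K^2/C$. For any $k\in\cK$ and any interval $I$,
\[
\cT_k^L(I)=M_k(I)-D_k(I)+O\!\left(K^{23/12+\eps}+K^{7/2+\eps}\frac LT\right).
\]
\end{proposition}

\begin{proof}
A prime is not a square, so \eqref{eq_pet} has no diagonal term here and
\[
\cT_k^L(I)=\frac{\pi(k-1)}6\sum_{\ell,c\ge1}\frac{V(\ell/L)}{\ell c}\sum_{p\in I}S(p,\ell^2;c)J_{k-1}\!\left(\frac{4\pi\ell\sqrt p}{c}\right)\log p.
\]
The argument of the Bessel function is at most $(K/10)(C_1\ell/c)$. By the last bound in \eqref{eq_bounds}, its value is at most $(C_1\ell/2c)^{k-1}$ in modulus. The terms with $c>C_1\ell$ therefore contribute $O(1)$.

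In the other terms, $p>c$. By Lemma \ref{lem_kloos}, we may replace $S(p,\ell^2;c)$ by $S^\sharp(p)$, where
\[
S^\sharp(n)\coloneqq\sum_{r\mid c}\ \sumst_{\chi\bmod r}s(\ell,c,\chi)\chi(n).
\]
We next replace the sum over the primes by a sum over all $n\in I$ with weight $\Lambda(n)$. Recall from \eqref{eq_bounds} that $J_{k-1}\ll K^{-1/3}$. The proper prime powers coprime to $c$ have total weight $O(K)$, and Weil's bound gives $|S^\sharp(n)|\le\tau(c)\sqrt c$ for them. They contribute
\[
\ll K^{5/3}\sum_{\ell\le2L}\ \sum_{c\le C_1\ell}\frac{\tau(c)}{\ell\sqrt c}\ll K^{5/3+\eps}L^{1/2}\le K^{23/12+\eps}.
\]
The prime powers which are not coprime to $c$ have total weight $O(\log^2K)$. Since $|S^\sharp(n)|\le c^2$, they contribute $O(K^{2/3+\eps}L^2)$, which is smaller.

Finally, we insert \eqref{eq_explicit} by partial summation. Its first two terms give $M_k(I)-D_k(I)$. On $I$, the argument of the Bessel function is $O(K\ell/c)=O(KL/r)$. By \eqref{eq_var}, the supremum and the total variation of this function are $O(K^{1/2}L/r)$. In view of \eqref{eq_weights}, the error term of \eqref{eq_explicit} contributes
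\[
\ll K\cdot\frac{K^{2+\eps}}{T}\sum_{r\ll L}\frac{\varphi(r)}{r}\cdot\frac{K^{1/2}L}{r}\ll K^{7/2+\eps}\frac LT.\qedhere
\]
\end{proof}

\subsection{Contribution of the trivial character}
For a real number $x$ with $|x-K|\le K/10$, write $I(x)\coloneqq(e_1N(x),e_2N(x)]$.

\begin{proposition}\label{prop_main}
Let $K\to\infty$ and $L\to\infty$ with $L\le K^{1/2}$.
\begin{enumerate}
\item Uniformly for $k\in\cK$,
\[
M_k(I(k))=\frac{k}{12}\sqrt{N(k)}\,\bigl(\nu_{1/3}(E)+o(1)\bigr).
\]
\item If $\cW$ is as in Theorem \ref{thm_C}, then
\[
\frac1{\#\cW}\sum_{k\in\cW}M_k(I(K))=\frac K{12}\sqrt{N(K)}\,\bigl(\nu_{1/2}(E)+o(1)\bigr).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $B_k$ be the function of Lemma \ref{lem_airy} and let $I=(x_1,x_2]$. Substituting $y=4\pi\ell\sqrt x/c$ and using the value of $s(\ell,c,\mathbf{1})$, we find
\begin{equation}\label{eq_mainB}
M_k(I)=\frac{k-1}{12}\sqrt{N(k)}\sum_{\ell\ge1}\ \sum_{c\le C_1\ell}b(\ell,c)V\!\left(\frac\ell L\right)\bigl(B_k(Y_2)-B_k(Y_1)\bigr),
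\end{equation}
where
\[
Y_j\coloneqq\frac{4\pi\ell\sqrt{x_j}}c,\qquad b(\ell,c)\coloneqq\frac{\mu(c)\,S(0,\ell^2;c)\,c}{\varphi(c)\,\ell^3}.
\]
Write $\ell=ag$ and $c=qg$ with $(a,q)=1$. Then $b(\ell,c)$ vanishes unless $qg$ is squarefree. In that case the Ramanujan sum $S(0,\ell^2;c)$ equals $\mu(q)\varphi(g)$, so that
\[
b(ag,qg)=\frac{\mu(q)^2q}{\varphi(q)a^3}\cdot\frac{\mu(g)}{g^2}.
\]
Since $\sum_{q\le C_1a}q/\varphi(q)\ll a$, the series $\sum_\ell\sum_{c\le C_1\ell}|b(\ell,c)|$ converges. Moreover,
\begin{equation}\label{eq_atom}
\sum_{g\ge1}b(ag,qg)=\frac{\mu(q)^2q}{\varphi(q)a^3}\cdot\frac1{\zeta(2)}\prod_{p\mid q}\left(1-\frac1{p^2}\right)^{-1}=\nu\bigl(\{(q/a)^2\}\bigr).
\end{equation}
In the non-zero terms of \eqref{eq_mainB} we have $K\ll Y_j\ll K^{3/2}$, so $B_k(Y_j)\ll1$ by Lemma \ref{lem_airy}. By dominated convergence, it is enough to find the limit of $B_k(Y_j)$ for a fixed pair $(\ell,c)$.

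In case (1), $Y_j=(k-1)\sqrt{e_j}\,\ell/c$. By Lemma \ref{lem_airy},
\[
B_k(Y_j)\longrightarrow
\begin{cases}
1&\text{if }(c/\ell)^2<e_j,\\
1/2-1/6=1/3&\text{if }(c/\ell)^2=e_j,\\
0&\text{if }(c/\ell)^2>e_j.
\end{cases}
\]
As $C_1\ge\sqrt{e_2}$, every pair with $(c/\ell)^2\in E$ occurs in \eqref{eq_mainB}. Thus (1) follows from \eqref{eq_atom}.

In case (2), $Y_j=(K-1)\sqrt{e_j}\,\ell/c$ and $k\sim K$ uniformly on $\cW$. The first and third limits are unchanged. If $(c/\ell)^2=e_j$, then $Y_j=K-1$. In this case $B_k(Y_j)$ tends to $1$ uniformly for $k\le K-\sqrt K$, and to $0$ uniformly for $k\ge K+\sqrt K$. Its mean over $\cW$ therefore tends to $1/2$, which gives (2).
\end{proof}

\section{Murmurations for almost all weights}\label{sec_single}

\subsection{A mean value theorem over the weight}
The aim of this part is to show that $\cT_k$ is close to $M_k$ for most $k$, even when the interval varies arbitrarily with $k$.

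\begin{theorem}\label{thm_mean}
Let $L=K^{1/100}$. For any choice of intervals $I_k$,
\[
\sum_{k\in\cK}\bigl|\cT_k(I_k)-M_k(I_k)\bigr|\ll K^3(\log K)^{13}\,\Omega^{-1/100}+K^{3-1/200+\eps}.
\]
\end{theorem}

\begin{proof}
Take $T=K^{31/20}$. Proposition \ref{prop_remove}, with $H=K/10$, gives an error $O(K^{3-1/200+\eps})$. The errors in Proposition \ref{prop_formula} add up to $O(K^{3-1/25+\eps})$. It remains to bound $\sum_k|D_k(I_k)|$.

Fix $(\ell,c,\chi)\in\mathcal{X}$ and put
\[
a\coloneqq\frac{4\pi\ell}c,\qquad g(x)\coloneqq\sum_{|\gamma|\le T}x^{\rho},\qquad
\Delta(\chi)\coloneqq\sum_{|\gamma|\le T}K^{-4(1-\beta)}.
\]
There are $O(\log K)$ zeros in each unit interval of ordinates, whence
\[
\int_{\cI}|g(x)|^2\frac{\mathrm{d}x}x\ll\sum_{\rho,\rho'}\frac{K^{2\beta+2\beta'}}{1+|\gamma-\gamma'|}\ll K^4(\log K)^2\Delta(\chi).
\]
By \eqref{eq_orth}, the functions $\sqrt{k-1}\,J_{k-1}(a\sqrt x)$ are orthonormal in $L^2((0,\infty),\mathrm{d}x/x)$. Bessel's inequality and Lemma \ref{lem_max} give
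\[
\sum_{k\in\cK}(k-1)\left|\int_{I_k}g(x)J_{k-1}(a\sqrt x)\frac{\mathrm{d}x}x\right|^2\ll K^4(\log K)^4\Delta(\chi),
\]
uniformly in $a$. By the Cauchy--Schwarz inequality,
\[
\sum_{k\in\cK}(k-1)\left|\int_{I_k}g(x)J_{k-1}(a\sqrt x)\frac{\mathrm{d}x}x\right|\ll K^3(\log K)^2\Delta(\chi)^{1/2}.
\]
Summing over $\mathcal{X}$ with the help of \eqref{eq_weights}, we get
\begin{equation}\label{eq_Dk}
\sum_{k\in\cK}|D_k(I_k)|\ll K^3(\log K)^5\max_{1\le R\ll L}\ \frac1R\sum_{R/2<r\le R}\ \sumst_{\chi\bmod r}\Delta(\chi)^{1/2}.
\end{equation}

Let $\alpha\coloneqq99/100$. There are at most $R^2$ characters in the last sum. By H\"older's inequality with exponent $2\alpha$, the quantity under the maximum is at most
\[
\Bigl(R^{2\alpha-2}\sum_{\chi}\Delta(\chi)^\alpha\Bigr)^{1/(2\alpha)}\le
\Bigl(R^{-1/50}\sum_\chi\sum_{|\gamma|\le T}K^{-3.96(1-\beta)}\Bigr)^{50/99}.
\]
For each zero in this sum, $R^{-1/50}K^{-(1-\beta)/50}\le\Omega^{-1/50}$. We also have $(R^2T)^{5/2}\ll K^{3.925}$. Cutting the range $\beta\ge1/2$ into strips of width at most $1/\log K$, we deduce from Proposition \ref{prop_density} that
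\[
\sum_\chi\sum_{|\gamma|\le T}K^{-3.94(1-\beta)}\ll(\log K)^{15}.
\]
The maximum in \eqref{eq_Dk} is thus $O(\Omega^{-1/100}(\log K)^8)$, and the theorem follows.
\end{proof}

\subsection{Proof of Theorems \ref{thm_A} and \ref{thm_B}}
The conditions $p/N(k)\in E$ and $p\in I(k)$ differ for at most one prime, which contributes $O(k\log k)$ to $\cT_k$. By the prime number theorem and the formula $\#\Hk=k/12+O(1)$,
\begin{equation}\label{eq_ratio}
\cM\bigl(\{k\},N(k)\bigr)=(1+o(1))\,\frac{12\,\cT_k(I(k))}{k\sqrt{N(k)}\,|E|}+o(1).
\end{equation}
Let $K$ be large in terms of $\eta$ and $E$. By \eqref{eq_ratio} and Proposition \ref{prop_main}(1), any $k\in\cK$ for which \eqref{eq_single} fails satisfies
\[
\bigl|\cT_k(I(k))-M_k(I(k))\bigr|\gg_\eta K^2.
\]
By Theorem \ref{thm_mean}, the number of such $k$ is
\[
\ll_\eta K(\log K)^{13}\,\Omega^{-1/100}+K^{1-1/200+\eps}.
\]
By Lemma \ref{lem_omega}, this is $O(K(\log K)^{-A})$ for every $A$. Under $\mathrm{Z}(\theta)$ it is $O(K^{1-(1-\theta)/100+\eps})$, because $\theta\ge1/2$. The sets $\cK$ attached to the numbers $(9/11)^jK$, $j\ge0$, cover all even integers up to $K$. Summing over $j$ proves both theorems.\qed

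\section{Murmurations in short windows}\label{sec_window}

Throughout this section, $\cW$ and $H$ are as in Theorem \ref{thm_C}. We write the lower bound for $H$ as $H\ge K^{1/2+2\delta}$, with $0<\delta<1/4$ fixed. We choose
\[
L=K^{1/2-\delta},\qquad T=K^2/C,\qquad I=I(K).
\]

\subsection{Summation of the Bessel functions over the window}
Let
\[
F(y)\coloneqq\sum_{k\in\cW}(k-1)J_{k-1}(y),\qquad\widetilde F(s)\coloneqq\int_0^\infty F(y)y^{s-1}\dd y.
\]

\begin{lemma}\label{lem_mellin}
For every real number $t$,
\[
\widetilde F(it)\ll\frac{K}{K/H+|t|}+\frac{HK}{HK+|t|},\qquad\widetilde F(-1+it)\ll\frac1{1+|t|}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq_mellin}, the Mellin transform of $J_m$ is $2^{s-1}G_m(s)$, where
\[
G_m(s)\coloneqq\frac{2Q_m(s)}{m-s},\qquad Q_m(s)\coloneqq\frac{\Gamma((m+s)/2)}{\Gamma((m-s)/2)}.
\]
From $Q_{m+2}=Q_m\,(m+s)/(m-s)$ we get the two identities
\begin{equation}\label{eq_tele}
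mG_m=Q_{m+2}+Q_m,\qquad sG_m=Q_{m+2}-Q_m.
\end{equation}
Let $s=-j+it$ with $j\in\{0,1\}$. We have $|Q_m(it)|=1$ and $|Q_m(-1+it)|=2/|m-1+it|$. Hence $Q_m(s)\ll(K+|t|)^{-j}$ for $m\asymp K$.

Among even integers, the condition $k\equiv k_0\pmod4$ is detected by $(1+i^{k-k_0})/2$. By the first identity in \eqref{eq_tele}, the alternating sum telescopes:
\[
\sum_{|k-K|\le H}i^k(k-1)G_{k-1}(s)=\sum_{|k-K|\le H}i^k\bigl(Q_{k+1}(s)+Q_{k-1}(s)\bigr)\ll(K+|t|)^{-j}.
\]
By the second identity and partial summation, we have for $s\neq0$
\[
\sum_{|k-K|\le H}(k-1)G_{k-1}(s)=\frac1s\sum_{|k-K|\le H}(k-1)\bigl(Q_{k+1}(s)-Q_{k-1}(s)\bigr)\ll\frac K{|s|}(K+|t|)^{-j}.
\]
Therefore $\widetilde F(s)\ll(1+K/|s|)(K+|t|)^{-j}$. For $j=1$, this is the second claim. For $j=0$, it gives the first claim when $K/H\le|t|\le HK$. For other $t$, use the termwise bound $\widetilde F(it)\ll HK/(K+|t|)$.
\end{proof}

\begin{lemma}\label{lem_onezero}
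Let $(\ell,c,\chi)\in\mathcal{X}$, with $\chi$ of conductor $r$. If $0\le\beta\le1$ and $|\gamma|\le K^2$, then
\[
\int_Ix^{\rho-1}F\!\left(\frac{4\pi\ell\sqrt x}c\right)\mathrm{d}x\ll HK^{2\beta}(\log K)\left(\min\Bigl(1,\frac L{|\gamma|}\Bigr)+\frac LK\min\Bigl(1,\frac{KL}{r|\gamma|}\Bigr)\right).
\]
\end{lemma}

\begin{proof}
Put $a=4\pi\ell/c$ and $Y=aK$. The integral equals $2a^{-2\rho}\int_{Y_1}^{Y_2}y^{2\rho}F(y)\,\mathrm{d}y/y$, where $Y_1\asymp Y_2\asymp Y$. For $j\in\{0,1\}$, the function $y^{-j}F(y)$ is integrable and square integrable with respect to $\mathrm{d}y/y$. Parseval's formula for the Mellin transform gives
\[
\int_{Y_1}^{Y_2}y^{2\rho}F(y)\frac{\mathrm{d}y}y=\frac1{2\pi}\int_{\mathbb{R}}\widetilde F(-j+it)\int_{Y_1}^{Y_2}y^{2\rho+j-it}\frac{\mathrm{d}y}y\dd t
\ll Y^{2\beta+j}\int_{\mathbb{R}}\frac{|\widetilde F(-j+it)|}{1+|t-2\gamma|}\dd t.
\]
For $U\ge1$ we have the elementary estimate
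\[
\int_{\mathbb{R}}\frac{\mathrm{d}t}{(U+|t|)(1+|t-2\gamma|)}\ll\frac{\log(2+U+|\gamma|)}{U+|\gamma|}.
\]
Using Lemma \ref{lem_mellin} for both values of $j$, we bound the integral in the statement by
\[
K^{2\beta}(\log K)\min\left(\frac K{K/H+|\gamma|}+1,\ \frac Y{1+|\gamma|}\right).
\]
This minimum is at most $H\min(1,K/(H|\gamma|))+\min(1,Y/|\gamma|)$. To conclude, note that $K/H\le L$ and $Y\ll KL/r$.
\end{proof}

\subsection{Contribution of the zeros}

\begin{theorem}\label{thm_window}
We have
\[
\sum_{k\in\cW}\bigl(\cT_k(I)-M_k(I)\bigr)\ll HK^2\left((\log K)^{20}\,\Omega^{-\delta/2}+K^{-\delta/4}\right).
\]
\end{theorem}

\begin{proof}
Since $H\ge L$ and $HL\ge K^{1+\delta}$, the error in Proposition \ref{prop_remove} is
\[
\ll HK^{2+\eps}\left(\frac{K}{HL}\right)^{1/2}\le HK^{2-\delta/2+\eps}.
\]
The errors in Proposition \ref{prop_formula} add up to $O(HK^{23/12+\eps}+HK^{2-\delta+\eps})$. All these terms are $O(HK^{2-\delta/4})$. By \eqref{eq_weights} and Lemma \ref{lem_onezero},
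\[
\sum_{k\in\cW}D_k(I)\ll HK^2(\log K)^3(\Sigma_1+\Sigma_2),
\]
where
\begin{align*}
\Sigma_1&\coloneqq\sum_{r\ll L}\frac1r\ \sumst_{\chi\bmod r}\ \sum_{\substack{|\gamma|\le T\\\beta\ge1/2}}K^{-2(1-\beta)}\min\Bigl(1,\frac L{|\gamma|}\Bigr),\\
\Sigma_2&\coloneqq\frac LK\sum_{r\ll L}\frac1r\ \sumst_{\chi\bmod r}\ \sum_{\substack{|\gamma|\le T\\\beta\ge1/2}}K^{-2(1-\beta)}\min\Bigl(1,\frac{KL}{r|\gamma|}\Bigr).
\end{align*}

We cut each sum into $O((\log K)^3)$ pieces. On a piece, we require that $R/2<r\le R$ and $u-1/\log K\le1-\beta\le u$, where $1\le R\ll L$ and $0<u\le1/2$. We also require either $|\gamma|\le U$, or $2^{m-1}U<|\gamma|\le2^mU$ for a given $m\ge1$. Here $U=L$ for $\Sigma_1$ and $U=KL/R$ for $\Sigma_2$. A piece which is not empty satisfies
\begin{equation}\label{eq_nonempty}
RK^u\ge\Omega.
\end{equation}

Write $\kappa=\kappa(u)$ and apply Proposition \ref{prop_density}. The dependence on $m$ is through the factor $2^{m(\kappa-1)}\le1$. Up to a factor $O((\log K)^{14})$, a piece of $\Sigma_1$ is therefore at most
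\[
X_1\coloneqq R^{2\kappa-1}L^\kappa K^{-2u}.
\]
Likewise, since $K\ge L^2$ and $\kappa\le1$, a piece of $\Sigma_2$ is at most
\[
\frac{L}{KR}(RKL)^\kappa K^{-2u}\le X_2\coloneqq R^{\kappa-1}L^{3\kappa-1}K^{-2u}.
\]
We have $\kappa\le4u$. We also have $3\kappa-1\le4u$, because
\[
4u+1-\frac{9u}{1+u}=\frac{(2u-1)^2}{1+u}\ge0.
\]
As $1\le R\ll L$, it follows that
\[
X_1+X_2\ll L^{\max(\kappa,3\kappa-1)}K^{-2u}\le L^{4u}K^{-2u}=K^{-4\delta u}.
\]
If $u\ge1/10$, this is at most $K^{-\delta u}K^{-3\delta/10}\ll(RK^u)^{-\delta/2}$, since $R\ll K^{1/2}$. If $u\le1/10$, then $\kappa\le1/4$ and we keep the power of $R$:
\[
X_1+X_2\ll R^{-1/2}K^{-4\delta u}\le(RK^u)^{-\delta/2}.
\]
By \eqref{eq_nonempty}, we conclude that $\Sigma_1+\Sigma_2\ll(\log K)^{17}\Omega^{-\delta/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_C}}
We have $\#\cW\sim H/2$, and $k\sim K$ on $\cW$. As for \eqref{eq_ratio},
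\[
\cM\bigl(\cW,N(K)\bigr)=(1+o(1))\,\frac{12}{K\sqrt{N(K)}\,|E|}\cdot\frac1{\#\cW}\sum_{k\in\cW}\cT_k(I)+o(1).
\]
By Theorem \ref{thm_window} and Lemma \ref{lem_omega}, replacing $\cT_k(I)$ by $M_k(I)$ changes the right-hand side by $o(1)$. Proposition \ref{prop_main}(2) then gives the limit $\nu_{1/2}(E)/|E|$.\qed

\appendix

\section{Analytic and arithmetic tools}\label{sec_tool}

\subsection{On a maximal inequality}
The following lemma is the classical argument of Rademacher and Menshov.

\begin{lemma}\label{lem_max}
Let $\mathfrak{m}$ be a measure on $\cI$ and let $(\phi_i)$ be a finite family in $L^2(\mathfrak{m})$. Assume that $\sum_i|\int g\phi_i\dd\mathfrak{m}|^2\le B\int|g|^2\dd\mathfrak{m}$ for all $g\in L^2(\mathfrak{m})$. If the intervals $I_i$ have at most $n$ distinct endpoints altogether, with $n\ge2$, then
\[
\sum_i\Bigl|\int_{I_i}g\phi_i\dd\mathfrak{m}\Bigr|^2\ll B(\log n)^2\int|g|^2\dd\mathfrak{m}.
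\]
\end{lemma}

\begin{proof}
The endpoints determine fewer than $n$ consecutive cells, which we number in order. Call \emph{block} a union of the cells whose numbers lie in a range $(h2^j,(h+1)2^j]$. Each $I_i$ is a disjoint union of $O(\log n)$ blocks. By the Cauchy--Schwarz inequality, the left-hand side is
\[
\ll(\log n)\sum_{\text{blocks }\mathcal{B}}\ \sum_i\Bigl|\int_{\mathcal{B}}g\phi_i\dd\mathfrak{m}\Bigr|^2\le B(\log n)\sum_{\text{blocks }\mathcal{B}}\int_{\mathcal{B}}|g|^2\dd\mathfrak{m}.
\]
Each cell lies in $O(\log n)$ blocks, which gives the result.
\end{proof}

\subsection{On Bessel functions}
Let $m,n\ge1$ be integers and let $y>0$. We have the recurrences
\begin{equation}\label{eq_rec}
2mJ_m(y)=y\bigl(J_{m-1}(y)+J_{m+1}(y)\bigr),\qquad2J_m'(y)=J_{m-1}(y)-J_{m+1}(y),
\end{equation}
and the bounds
\begin{equation}\label{eq_bounds}
|J_m(y)|\le m^{-1/3},\qquad|J_m(y)|\le y^{-1/3},\qquad|J_m(y)|\le\frac{(y/2)^m}{m!}\le\left(\frac{ey}{2m}\right)^m.
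\end{equation}
The first two bounds are in \cite{Lan}. By \cite[\S 13.24 and \S 13.41]{Wa},
\begin{align}
\int_0^\infty J_m(y)y^{s-1}\dd y&=2^{s-1}\frac{\Gamma((m+s)/2)}{\Gamma((m-s)/2+1)}&&(-m<\Re s<1/2),\label{eq_mellin}\\
\int_0^\infty J_m(y)J_n(y)\frac{\mathrm{d}y}y&=\frac{\delta_{m,n}}{2m}&&(m\equiv n\bmod2).\label{eq_orth}
\end{align}
By \eqref{eq_orth} and the Cauchy--Schwarz inequality, $\int_0^Y|J_m(y)|\dd y\le Y/(2\sqrt m)$. With \eqref{eq_rec}, this gives for $m\ge2$
\begin{equation}\label{eq_var}
\int_0^Y|J_m'(y)|\dd y\ll\frac Y{\sqrt m}.
\end{equation}

\begin{lemma}\label{lem_airy}
The function
\[
\Phi(t)\coloneqq\int_0^\infty\sin\Bigl(tv-\frac{v^3}6\Bigr)\frac{\mathrm{d}v}v
\]
is bounded on $\mathbb{R}$. It satisfies $\Phi(0)=-\pi/6$, and $\Phi(t)\to\pm\pi/2$ as $t\to\pm\infty$. For even $k\ge2$ and $Y\ge1$, the function $B_k(Y)\coloneqq(k-1)^{-1}\int_0^YyJ_{k-1}(y)\dd y$ satisfies
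\[
B_k(Y)=\frac1\pi\Phi\!\left(\frac{Y+k}{Y^{1/3}}\right)+\frac1\pi\Phi\!\left(\frac{Y-k}{Y^{1/3}}\right)+O\!\left(Y^{-1/9}+\frac{Y^{2/3}}k\right).
\]
\end{lemma}

\begin{proof}
By van der Corput's third derivative test, the integral of $e^{i(tv-v^3/6)}$ over any bounded range is $O(1)$. So the part $v\ge v_0$ of $\Phi(t)$ is $O(1/v_0)$, uniformly in $t$. On $[0,1]$ the integrand is $\sin(tv)/v+O(1)$, whence $\Phi$ is bounded. The limits at $\pm\infty$ follow from Dirichlet's integral and the Riemann--Lebesgue lemma on $[0,v_0]$. The substitution $z=v^3/6$ gives the value at $0$.

By \eqref{eq_rec}, we have $(yJ_k(y))'=yJ_{k-1}(y)-(k-1)J_k(y)$. Therefore
\[
B_k(Y)=\int_0^YJ_k(y)\dd y+\frac{YJ_k(Y)}{k-1},
\]
and the last term is $O(Y^{2/3}/k)$ by \eqref{eq_bounds}. Now integrate Bessel's formula $\pi J_k(y)=\int_0^\pi\cos(y\sin\vartheta-k\vartheta)\dd\vartheta$ with respect to $y$, and pair $\vartheta$ with $\pi-\vartheta$. Since $k$ is even, we obtain
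\[
\int_0^YJ_k(y)\dd y=\frac1\pi\sum_\pm\int_0^{\pi/2}\frac{\sin\phi_\pm(\vartheta)}{\sin\vartheta}\dd\vartheta,\qquad\phi_\pm(\vartheta)\coloneqq Y\sin\vartheta\pm k\vartheta.
\]
We have $|\phi_\pm'''|\gg Y$ on $[0,\pi/4]$ and $|\phi_\pm''|\gg Y$ on $[\pi/4,\pi/2]$. Hence the integral of $e^{i\phi_\pm}$ between any two points of $[0,\pi/2]$ is $O(Y^{-1/3})$. Put $\vartheta_0\coloneqq Y^{-2/9}$. The range $\vartheta\ge\vartheta_0$ contributes $O(Y^{-1/3}/\vartheta_0)=O(Y^{-1/9})$.

For $\vartheta\le\vartheta_0$, replace $1/\sin\vartheta$ by $1/\vartheta$ and $\phi_\pm(\vartheta)$ by $(Y\pm k)\vartheta-Y\vartheta^3/6$. This costs $O(\vartheta_0^2+Y\vartheta_0^5)=O(Y^{-1/9})$. Finally, set $v=Y^{1/3}\vartheta$ and extend the integral beyond $v_0=Y^{1/9}$, at a cost $O(Y^{-1/9})$.
\end{proof}

\subsection{On Kloosterman sums}
Weil's bound states that $|S(n,m;c)|\le\tau(c)\sqrt c$ when $(n,c)=1$. We also need the expansion of a Kloosterman sum into characters.

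\begin{lemma}\label{lem_kloos}
For $\ell,c\ge1$ there are complex numbers $s(\ell,c,\chi)$ such that
\[
S(n,\ell^2;c)=\sum_{r\mid c}\ \sumst_{\chi\bmod r}s(\ell,c,\chi)\chi(n)
\]
for all $n$ coprime to $c$. They satisfy
\[
|s(\ell,c,\chi)|\le\frac{r\,(c/r,\ell)}{\varphi(c)},\qquad s(\ell,c,\mathbf{1})=\frac{\mu(c)\,S(0,\ell^2;c)}{\varphi(c)}.
\]
\end{lemma}

\begin{proof}
Put $G(m)\coloneqq\sum_{x\bmod c,\ (x,c)=1}\overline\chi(x)e^{2\pi imx/c}$. Opening the Kloosterman sum gives
\[
\sum_{\substack{n\bmod c\\(n,c)=1}}\overline\chi(n)S(n,\ell^2;c)=G(1)G(\ell^2).
\]
By orthogonality, the expansion holds with $s(\ell,c,\chi)=G(1)G(\ell^2)/\varphi(c)$. This gives the value at $\chi=\mathbf{1}$.

Write $c=rd$. The Gauss sum $G(1)$ vanishes unless $d$ is squarefree and coprime to $r$, and then $|G(1)|=\sqrt r$ (see \cite[\S 3.4]{IK}). In that case, the Chinese remainder theorem gives $|G(\ell^2)|\le\sqrt r\,|S(0,\ell^2;d)|\le\sqrt r\,(d,\ell)$.
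\end{proof}

\end{document}
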